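\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Bounds of optimal order for the fractal exponent\\
of the dipolar Lloyd model at strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
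We study oscillators on $\Z^d$, $d\ge2$, with independent Cauchy energies and a dipole--dipole coupling of small strength $\lambda$. At every energy $E$, the typical local density of states at distance $t$ from the real axis behaves like $t^{1-D}$, where $D$ is bounded above and below by constant multiples of $\lambda/(1+E^2)$. For this model, this confirms Levitov's prediction of a critical phase with a fractal exponent proportional to the coupling.
\end{abstract}

\section{Introduction}
Let $d\ge2$ and $m\ge1$. Let $V_x$, $x\in\X:=\Z^d\times\{1,\dots,m\}$, be independent random variables with the Cauchy density $1/(\pi(1+v^2))$. Let $K$ be a smooth even function on $\R^d\setminus\{0\}$ whose values are real symmetric $m\times m$ matrices. Assume that $K$ is homogeneous of degree $-d$ and has mean zero on the Euclidean unit sphere. On $\ell^2(\X)=\ell^2(\Z^d;\C^m)$ introduce the operator
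\[
H=\lambda T+V,\qquad (T\psi)(u)=\sum_{v\ne u}K(u-v)\psi(v),\qquad\lambda>0 .
\]
The operator $T$ is bounded (Lemma \ref{kernel}). The main example is the dipole--dipole interaction
\begin{equation}\label{dipole}
m=d,\qquad K(u)=\frac{\|u\|^2I-d\,uu^{\sf T}}{\|u\|^{d+2}} .
\end{equation}
Write $G(z)=(H-z)^{-1}$, and let $\mu_x$ be the spectral measure of $H$ for the basis vector $e_x$. The typical local density of states is
\[
\rho_x(z)=\exp\E\log\im G_{xx}(z).
\]

Suppose for a moment that the kernel decays like a power with exponent larger than $d$. Then the spectrum is pure point for small $\lambda$ by the theorem of Aizenman and Molchanov \cite{AM}; see \cite{Shi,JS} for later results on power-law hopping. In that case $\im G_{xx}(E+it)$ has order $t$ for almost every $E$. On absolutely continuous spectrum it has order one.

Anderson \cite{An} observed that his argument for localization fails at the dipolar decay rate. Levitov \cite{L1,L2} predicted, by a renormalization of resonant pairs, that weakly coupled dipoles form a critical phase with fractal exponents proportional to the coupling. See \cite{ME,AAE} for further heuristic results and \cite{DASS} for numerical ones. A rigorous criterion for delocalization by resonances is given in \cite{AW}. We know of no earlier proof that a fractal exponent of the dipolar model is positive. Here we determine its order.

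\begin{thm}\label{main}
Assume that the matrices $K(u)$, $u\ne0$, have no common eigenvector in $\C^m$. Then there are positive constants $\lambda_0,c_1,c_2$, depending on $K$ only, with the following property. For $0<\lambda\le\lambda_0$ and every $E\in\R$ there is a constant $C_0=C_0(K,\lambda,E)$ such that
\begin{equation}\label{mainbound}
C_0^{-1}\,t^{1-c_1\lambda/(1+E^2)}\le\rho_x(E+it)\le C_0\,t^{1-c_2\lambda/(1+E^2)}
\end{equation}
for all $x\in\X$ and $0<t<1$. The upper bound holds without the assumption on eigenvectors.
\end{thm}

The kernel \eqref{dipole} satisfies the assumption. Indeed, given $F\ne0$, choose $u$ not parallel to $F$ with $u^{\sf T}F\neq0$; then $K(u)F\notin\C F$.

\begin{cor}\label{cordim}
Under the conditions of Theorem \ref{main}, almost surely, for all $x$ and $\mu_x$-almost all $E$,
\begin{align*}
\limsup_{t\downarrow0}\frac{\log\mu_x([E-t,E+t])}{\log t}&\ge\frac{c_1\lambda}{1+E^2},\\
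\liminf_{t\downarrow0}\frac{\log\mu_x([E-t,E+t])}{\log t}&\le\frac{c_2\lambda}{1+E^2}.
\end{align*}
\end{cor}

By \cite[Chapter 10]{F}, the measure $\mu_x$ therefore vanishes on the Borel subsets of $[-E_0,E_0]$ of packing dimension less than $c_1\lambda/(1+E_0^2)$, and it is carried by a set of Hausdorff dimension at most $c_2\lambda$.

We do not prove that $\log\rho_x(E+it)/\log t$ has a limit. The Cauchy law is used in an essential way, and the lower bound does not cover aligned dipoles ($m=1$).

A Cayley transform reduces Theorem \ref{main} to a statement about a unitary Anderson model (compare \cite{HJS}). Fix $E$ and put
\[
S=\frac{\lambda T-E+i}{\lambda T-E-i},\qquad
\omega_x=\frac{V_x+i}{V_x-i},\qquad \eps=\frac{2\lambda}{1+E^2}.
\]
Then $S$ is unitary and equal to its transpose. The $\omega_x$ are independent and uniform on the unit circle. Let $D_w$ denote multiplication by a sequence $w$. Fix $o=(0,a)\in\X$. For $0\le\varrho<1$ put
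\[
\eta=1-\varrho^2,\qquad \cL(\varrho)=\E\log\|(1-\varrho SD_\omega)^{-1}e_o\|^2 .
\]

\begin{thm}\label{unitary}
Under the conditions of Theorem \ref{main}, there are constants $c,C>0$ depending on $K$ only such that
\[
c\,\eps\log\frac1\eta-C\le\cL(\varrho)\le C\eps\log\frac1\eta+C\log\frac1\eps .
\]
The upper bound holds without the assumption on eigenvectors.
\end{thm}

Both bounds rest on Theorem \ref{cond}, which says that the conductance of an annulus is typically $O(\eps^2)$ on every scale. It is proved by an induction over scales in the manner of \cite{FS}. The upper bound then follows from an estimate of Minami's type \cite{Mi}. For the lower bound we switch on the disorder in one cube per scale. Small conductance makes such a cube almost lossless, so its resonances turn the dipole moment of the wave. Herman's subharmonicity argument \cite{He} then gains a term of order $\eps$ on each scale.

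\medskip\noindent\emph{Notation.}
The constants $C,c>0$ depend on $K$ only, and $\lambda_0$ is decreased when necessary. On $\R^d$ we use the maximum norm $|u|$, and on $\C^m$ the Euclidean norm. Put $Q_r(u)=\{v\in\Z^d:|v-u|\le r\}$ and $Q_r=Q_r(0)$. A set $A\subset\Z^d$ is identified with $A\times\{1,\dots,m\}$. We write $|A|$ for its cardinality in $\X$ and $\chi_A$ for the projection onto $\ell^2(A)$. The symbol $\E_A$ denotes the expectation over $\omega_x$, $x\in A$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. Inner products are linear in the second argument.

\section{Estimation of moments of the conductance}
By a configuration we mean a sequence $w=\varrho\,\omega\mathbf 1_\Omega$ with $\Omega\subset\X$. Write $D=D_w$ and
\[
Z=(1-SD)^{-1},\qquad R=ZS=S(1-DS)^{-1}.
\]
Then $Z=1+RD$ and $R_{xy}=R_{yx}$. Since $Rf=S(f+DRf)$ and $S$ is unitary,
\begin{equation}\label{flux}
\sum_x(1-|w_x|^2)|(Rf)_x|^2=\|f\|^2+2\re\ip f{DRf}.
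\end{equation}
A superscript $A$ means that $w$ is replaced by zero on $A$. By \eqref{flux}, the operator $M_A=\chi_AR^A\chi_A$ is a contraction on $\ell^2(A)$. Put $D_A=\chi_AD$ and $\cT_A=D_A(1-M_AD_A)^{-1}\chi_A$. The resolvent identity $R=R^A+R^AD_AR$ gives
\begin{equation}\label{res}
R=R^A+R^A\cT_AR^A,\qquad \chi_AZ\chi_A=(1-M_AD_A)^{-1},
\end{equation}
and, after multiplication by $S^{-1}$,
\begin{equation}\label{res2}
(1-DS)^{-1}=(1-D^AS)^{-1}(1+\cT_AR^A).
\end{equation}

Multiply all $w_x$, $x\in A$, by one number $\xi$. For $|\xi|=1$ the law of $w$ is unchanged, and $\xi=0$ gives $w^A$. The operators above are holomorphic in $\xi$ for $|\xi|<1/\varrho$. For any Hilbert space valued function $\Phi$ with this property,
\begin{equation}\label{rot}
\E_A\Phi(w)=\Phi(w^A),\qquad \E_A\log\|\Phi(w)\|\ge\log\|\Phi(w^A)\| .
\end{equation}
The first relation is Lloyd's formula \cite{Ll}. Together with \eqref{flux} it shows that
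\begin{equation}\label{one}
\E_{\{x\}}\|\chi_BRe_x\|^2\le1\qquad\text{if }w=0\text{ on }B.
\end{equation}

Let $A,B$ be disjoint sets, one of them finite, and let $U\supset A\cup B$. For $w=\varrho\omega$ define the conductance
\[
\cC_U(A,B)=\|\chi_BR^U\chi_A\|_2^2=\cC_U(B,A).
\]

\begin{thm}\label{cond}
For $\lambda\le\lambda_0$ the following bounds hold uniformly in $\varrho$ and $U$. If $A\subset Q_s(u)$ and $\dist(A,B)>\ell\ge4$, then
\begin{equation}\label{cond1}
\E\,\cC_U(A,B)^{1/3}\le C(1+s/\ell)^d\eps^{2/3}.
\end{equation}
If $r=18^k$ with an integer $k\ge0$, then
\begin{equation}\label{cond2}
\E\min\{\cC_U(Q_r,Q_{3r}^c),\eps\}\le C\eps^2 .
\end{equation}
\end{thm}

The proof uses three lemmas. For an integer $r\ge1$ put
\[
\fm(r)=\sup_{\varrho,U}\E\,\cC_U(Q_r,Q_{3r}^c)^{1/3}.
\]

\begin{lem}\label{mono}
For every configuration and every deterministic vector $f$ that vanishes on $B$,
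\begin{equation}\label{mono1}
\E_B\sum_{x\in B}(1-|w_x|^2)|(Rf)_x|^2\le\|\chi_BR^Bf\|^2 .
\end{equation}
If $A\subset A'$, $B\subset B'$, and $A',B'$ are disjoint with one of them finite, then
\begin{equation}\label{mono2}
\E_{A'\cup B'}\,\cC_U(A,B)\le\cC_{U\cup A'\cup B'}(A',B').
\end{equation}
\end{lem}
\begin{proof}
By \eqref{rot}, the $\E_B$-mean of the right side of \eqref{flux} equals its value at $w^B$. By \eqref{rot} and convexity, the mean of each term with $x\notin B$ on the left side is at least its value at $w^B$. Subtraction gives \eqref{mono1}.

Apply \eqref{mono1} to the set $B'$ and the vectors $e_y$, $y\in A$. This yields $\E_{B'}\cC_U(A,B)\le\cC_{U\cup B'}(A,B')$. Repeating the step with the two sets exchanged gives \eqref{mono2}.
\end{proof}

\begin{lem}\label{cover}
If $A\subset Q_s(u)$ and $\dist(A,B)>4r$, then
\[
\E\,\cC_U(A,B)^{1/3}\le C(1+s/r)^d\fm(r).
\]
\end{lem}
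\begin{proof}
Tile $\Z^d$ by cubes $Q_r(v)$. At most $C(1+s/r)^d$ of them meet $A$, and for these $B\subset Q_{3r}(v)^c$. We have $\cC_U(A,B)=\sum_v\cC_U(A\cap Q_r(v),B)$. By \eqref{mono2}, concavity and translation invariance, the cube root of each term has mean at most $\fm(r)$. The cube root is subadditive, and the claim follows.
\end{proof}

\begin{lem}\label{step}
We have $\cC_U(Q_{18r},Q_{54r}^c)\le2\cC'+2\cC''$, where
\[
\E\,\cC'\le C\eps^2,\qquad \E(\cC'')^{1/3}\le C\fm(r)^2 .
\]
\end{lem}
\begin{proof}
For $k=1,\dots,9$ put $I_k=Q_{(14+4k)r}$ and $O_k=Q_{(18+4k)r}^c$, and let $\Gamma_k=(I_k\cup O_k)^c$ be the shell between them. We have to estimate $\cC_U(I_1,O_9)$. Put $U'=U\cup\Gamma_5$. By \eqref{res}, applied to the configuration $w^U$, the first claim holds with
\[
\cC'=\cC_{U'}(I_1,O_9),\qquad
\cC''=\|\chi_{O_9}R^{U'}\cT_{\Gamma_5}R^{U'}\chi_{I_1}\|_2^2 .
\]
Inequalities \eqref{mono2} and \eqref{hs} give $\E\,\cC'\le\|\chi_{O_5}S\chi_{I_5}\|_2^2\le C\eps^2$.

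Rotating the phases in $\Gamma_5$ and applying Lemma \ref{kolm}, we get
\[
\E(\cC'')^{1/3}\le C\,\E(X_1X_2)^{1/3},\qquad
X_1=\cC_{U'}(I_1,\Gamma_5),\quad X_2=\cC_{U'}(\Gamma_5,O_9).
\]
The variable $Y_k=\cC_{U\cup I_k\cup O_k}(I_k,O_k)$ depends only on the phases in $\Gamma_k$, so the $Y_k$ are independent. By Lemma \ref{cover}, $\E Y_k^{1/3}\le b:=C\fm(r)$.

Put $N_1=\min_{k\le4}Y_k$ and $N_2=\min_{k\ge6}Y_k$. These two variables are independent, and
\[
\E N_i\le\int_0^\infty\min\{1,b^4y^{-4/3}\}\,dy=4b^3 .
\]
By \eqref{mono2}, $\E_{I_k\cup O_k}X_1\le Y_k$ for $k\le4$, and $\E_{I_k\cup O_k}X_2\le Y_k$ for $k\ge6$. Hence $\E(X_i/N_i)\le4$, with the convention $0/0=0$. H\"older's inequality now gives
\[
\E(X_1X_2)^{1/3}\le\Big(\E\frac{X_1}{N_1}\;\E\frac{X_2}{N_2}\;\E N_1N_2\Big)^{1/3}\le Cb^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
By \eqref{mono2} and \eqref{hs},
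\[
\E\,\cC_U(Q_1,Q_3^c)\le\|\chi_{Q_1^c}S\chi_{Q_1}\|_2^2\le C\eps^2 .
\]
This proves \eqref{cond2} for $k=0$ and shows that $\fm(1)\le C\eps^{2/3}$. Lemma \ref{step} gives
\[
\fm(18r)\le C\eps^{2/3}+C\fm(r)^2 .
\]
For small $\eps$, induction yields $\fm(18^k)\le C\eps^{2/3}$ for all $k$. Lemma \ref{cover}, with $r=18^k$ chosen so that $4r\le\ell<72r$, gives \eqref{cond1}. For $k\ge1$, Lemma \ref{step} bounds the left side of \eqref{cond2} by
\[
2\E\,\cC'+\eps^{2/3}\E(2\cC'')^{1/3}\le C\eps^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{unitary}}
Let $w=\zeta\omega$ with $|\zeta|=\varrho$. This sequence has the same law as $\varrho\omega$. For $y\in\X$ put
\[
\psi_y(\zeta)=Ze_y,\qquad \alpha^y(\zeta)=(1-D^{\{y\}}S)^{-1}e_y,\qquad\theta_y(\zeta)=R^{\{y\}}_{yy}.
\]
The last two quantities do not depend on $\omega_y$. Relations \eqref{res2} and \eqref{flux} give
\begin{equation}\label{site}
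(1-DS)^{-1}e_y=\frac{\alpha^y}{1-w_y\theta_y},\qquad
\eta\|\alpha^y\|^2=1-\varrho^2|\theta_y|^2 .
\end{equation}
Since $D_\omega Z=(1-DS)^{-1}D_\omega$, we have $\|\psi_y\|=\|\alpha^y\|/|1-w_y\theta_y|$. Averaging over $\omega_y$, we obtain
\begin{equation}\label{site2}
\E_{\{y\}}\frac{\eta}{|1-w_y\theta_y|^2}=\frac1{\|\alpha^y\|^2},\qquad
\cL(\varrho)=\E\log\|\alpha^o\|^2\ge0 .
\end{equation}

\subsection{Estimation of $\cL$ from above}
The Laplacian in $\zeta$ of $\log\|\psi_y\|^2$ equals $4\dist(\psi_y',\C\psi_y)^2/\|\psi_y\|^2$. It is also the Laplacian of $\log\|\alpha^y\|^2$, so it does not depend on $\omega_y$. Moreover $\E_{\{y\}}\eta\|\psi_y\|^2=1$ by \eqref{site2}. Therefore
\begin{equation}\label{lap}
\varrho^{-1}(\varrho\cL'(\varrho))'=4\eta\,\E\dist(\psi_o'(\varrho),\C\psi_o(\varrho))^2 .
\end{equation}
Since $\|\psi_o'\|\le\|\psi_o\|/(1-\varrho)$, this quantity is at most $C\eta^{-2}$. We shall gain a factor $\eps$ when $\eta\le\eps$.

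Let $r$ be the largest power of $18$ with $\eta r^d\le\eps$. Put $A=Q_r$, $B=Q_{3r}$ and $O=B^c$, so that $c\eps\le\eta|A|\le C\eps$. On $\ell^2(B)$ put
\[
\widetilde Z=\chi_BZ^O\chi_B=(1-\zeta\chi_BSD_\omega\chi_B)^{-1},\qquad\widetilde\psi_y=\widetilde Ze_y\quad(y\in A).
\]

\subsubsection{Estimation of $\psi_y-\widetilde\psi_y$}
We have $(1-SD)\widetilde\psi_y=e_y-p_y$ with $p_y=w_y\chi_OR^Oe_y$. Thus $\psi_y-\widetilde\psi_y=Zp_y$. The operator $SD_\omega$ is unitary, so $\eta Z^*Z=Z+Z^*-1$. Also $\E_OZp_y=Z^Op_y=p_y$. It follows that
\[
\E_O\,\eta\|\psi_y-\widetilde\psi_y\|^2=\|p_y\|^2\le\|\chi_OR^Oe_y\|^2 .
\]
Sum over $y\in A$ and apply $\E_A$. By \eqref{one} the result is at most $|A|$. By the symmetry of $R^O$ and \eqref{mono1} it is also at most $\eta^{-1}\cC_{A\cup O}(A,O)$. Hence \eqref{cond2} gives
\[
\sum_{y\in A}\eta\,\E\|\psi_y-\widetilde\psi_y\|^2\le C\eps^2/\eta\le C\eps|A| .
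\]
With the same sets $A$ and $B$, this bound holds throughout the disc $|\zeta-\varrho|\le(1-\varrho)/2$. Cauchy's formula then yields, at $\zeta=\varrho$,
\begin{equation}\label{up1}
\sum_{y\in A}\E\Big(\eta\|\psi_y-\widetilde\psi_y\|^2+\eta^3\|\psi_y'-\widetilde\psi_y'\|^2\Big)\le C\eps|A| .
\end{equation}

\subsubsection{Estimation of $\widetilde Z$}
Let $z_1\ge z_2\ge\dots$ be the singular values of $\widetilde Z$. Write $\widetilde Z=Z_1+Z_2$, where $Z_1$ is the leading term of the singular value decomposition. Then $Z_1^2=\gamma Z_1$ with $|\gamma|\le z_1\le2/\eta$. Hence
\[
\|\widetilde Z^2-\gamma\widetilde Z\|_2^2=\|Z_1Z_2+Z_2Z_1+Z_2^2-\gamma Z_2\|_2^2\le16\sum_{k<l}z_k^2z_l^2 .
\]
We have $\eta\widetilde Z^*\widetilde Z\le\widetilde Z+\widetilde Z^*-1$. So $\eta^2\sum_{k<l}z_k^2z_l^2$ is at most the sum of the principal $2\times2$ minors of $\widetilde Z+\widetilde Z^*-1$. By \eqref{res} and Lemma \ref{minami}, each of these minors has mean at most one. Consequently
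\begin{equation}\label{up2}
\eta^3\,\E\|\widetilde Z^2-\gamma\widetilde Z\|_2^2\le C\eta|B|^2\le C\eps|A| .
\end{equation}

Since $\varrho\widetilde\psi_y'=(\widetilde Z^2-\widetilde Z)e_y$, inequalities \eqref{up1} and \eqref{up2} imply
\[
\sum_{y\in A}\eta^3\,\E\|\psi_y'-\varrho^{-1}(\gamma-1)\psi_y\|^2\le C\eps|A| .
\]
By translation invariance, \eqref{lap} is thus at most $C\eps\eta^{-2}$ for $\eta\le\eps$. One integration gives $\cL'\le C/\eta$ for all $\eta$, and $\cL'\le C\eps/\eta+C/\eps$ for $\eta\le\eps$. A second integration, starting from $\cL(0)=0$, proves the upper bound in Theorem \ref{unitary}.

\subsection{Estimation of $\cL$ from below}
For each unit vector $F\in\C^m$ there is a point $u$ with $|u|=1/2$ and $K(u)F\notin\C F$. By continuity and compactness, there are cubes $\mathcal Q_1,\dots,\mathcal Q_n$ in $\{1/4\le|u|\le3/4\}$ and a constant $c>0$ with the following property. To each unit vector $F$ one can assign measurably an index $i(F)$ and a unit vector $F^\perp$ orthogonal to $F$ such that
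\begin{equation}\label{turn}
\re\ip{F^\perp}{K(u)F}\ge c\qquad\text{for all }u\in\mathcal Q_{i(F)}.
\end{equation}

We shall choose first a small number $\vartheta$, then a large integer $\Lambda$, and then $\lambda_0$. The constants $C,c$ do not depend on these choices until the last step. We require that
\begin{equation}\label{par}
\Lambda\ge8,\qquad\vartheta\Lambda\ge4,\qquad\lambda+\eps^{1/2}+\Lambda^{-3/4}\le\vartheta .
\end{equation}

Let $i_1,i_2,\dots$ be independent and uniform on $\{1,\dots,n\}$, and independent of $\omega$. The results of Section 2 will be applied conditionally on these indices. Put $B_j=\Z^d\cap\Lambda^j\mathcal Q_{i_j}$ for $j\ge1$. For $j\ge0$ let $D_j$ be multiplication by $\varrho\omega\mathbf 1_{B_1\cup\dots\cup B_j}$. Define
\[
\alpha_j=(1-D_jS)^{-1}e_o,\qquad F_j=\sigma\alpha_j,\qquad\text{where }\ \sigma\alpha=\sum_{u}\alpha(u)\in\C^m .
\]
The vector $\alpha_j=e_o+D_jS\alpha_j$ is supported in $Q_{\Lambda^j}$, and $F_j$ is its total dipole moment. We have $|F_0|=1$. By \eqref{rot},
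\begin{equation}\label{sub}
\E_{B_{j+1}}\log|F_{j+1}|\ge\log|F_j| .
\end{equation}
Each $F_j$ is bounded, so $\log|F_j|$ is integrable. In particular $F_j\neq0$ almost surely.

\begin{lem}\label{sumrule}
For every $J\ge0$ we have $\cL(\varrho)\ge2\E\log|F_J|-C$.
\end{lem}
\begin{proof}
Take $w=\varrho\omega$ and $f\in\ell^2(\X)$. By \eqref{site} and \eqref{site2},
\[
\sum_y\E\frac{|\ip f{\alpha^y}|^2}{\|\alpha^y\|^2}=\eta\,\E\|(1-\varrho S^*D_\omega^*)^{-1}f\|^2=\|f\|^2 .
\]
The last equality follows by rotating all phases. Let $r=\Lambda^J$ and $\Phi_y=\sigma\chi_{Q_{2r}}\alpha^y$. Taking for $f$ the indicators of $Q_{2r}\times\{b\}$, $1\le b\le m$, we get
\[
\sum_y\E\frac{|\Phi_y|^2}{\|\alpha^y\|^2}=|Q_{2r}| .
\]
Now let $y=(u,a)$ with $u\in Q_r$. Apply \eqref{rot} to the complement of $u+(B_1\cup\dots\cup B_J)$. By translation invariance, $\E\log|\Phi_y|\ge\E\log|F_J|$ and $\E\log\|\alpha^y\|^2=\cL$. Jensen's inequality gives
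\[
(2r+1)^d\exp(2\E\log|F_J|-\cL)\le|Q_{2r}| .\qedhere
\]
\end{proof}

It remains to show that \eqref{sub} gains $c\eps$ on average. Fix $j\ge0$ and write
\[
r=\Lambda^{j+1},\qquad B=B_{j+1},\qquad\varphi=\chi_BS\alpha_j,\qquad\cT^-=D_j(1-SD_j)^{-1}.
\]
From now on $D$, $M_B$, $\cT_B$ and $R$ refer to the configuration of $D_{j+1}$. By \eqref{res2},
\begin{equation}\label{rec}
\alpha_{j+1}=\alpha_j+(1+\cT^-S)\cT_B\varphi,\qquad M_B=\chi_B(S+S\cT^-S)\chi_B .
\end{equation}

\subsubsection{Estimation of the higher multipoles}
Let $\mathcal H$ be the Sobolev space $H^{d+1}([-1,1]^d;\C^m)$, formed with normalized Lebesgue measure. For $\alpha$ supported in $Q_s$, let $\Pi_s\alpha\in\mathcal H^*$ be the functional $f\mapsto\sum_uf(u/s)^{\sf T}\alpha(u)$. Testing on constants gives $|\sigma\alpha|\le\|\Pi_s\alpha\|$. Point evaluations are bounded on $\mathcal H$, so $\|\Pi_s\|_2\le Cs^{d/2}$ for $s\ge1$. Put
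\[
\nu_j=\|\Pi_{\Lambda^j}\alpha_j\|,\qquad n_j=|F_j|+\Lambda^{-1/2}\nu_j .
\]

For $f\in\mathcal H$ the function $f(\cdot/\Lambda)-f(0)$ has norm at most $C\Lambda^{-1/2}\|f\|$. Indeed, derivatives of order $k>d/2$ gain the factor $\Lambda^{d/2-k}$ in $L^2$, and the derivatives of $f$ of order at most $d/2$ are bounded by the Sobolev embedding. Therefore $\|\Pi_r\alpha_j\|\le Cn_j$.

Let $u\in B$, and let $S(\cdot)$ be the smooth extension of the off-diagonal kernel of $S$ given by Lemma \ref{kernel}. The rows of the matrix function $v\mapsto S(u-\Lambda^jv)-S(u)$ have norm at most $C\eps r^{-d}\Lambda^{-1}$ in $\mathcal H$. With $\kappa$ as in that lemma, we conclude that
\begin{equation}\label{field}
|\varphi(u)-\kappa K(u)F_j|\le C\eps r^{-d}(\lambda|F_j|+\Lambda^{-1}\nu_j).
\end{equation}
In particular $\|\varphi\|\le C\eps r^{-d/2}n_j$.

Scattering by the earlier cubes is measured by
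\[
\beta=r^{-d/2}\|\Pi_r\cT^-S\chi_B\|_2+\|\chi_BS\cT^-S\chi_B\|_2 .
\]
The operator $\cT^-$ acts in $\ell^2(Q_{r/\Lambda})$, and $\|\chi_{Q_{r/\Lambda}}S\chi_B\|_2\le C\eps$ by \eqref{hs}. Rotating the phases in $Q_{r/\Lambda}$ and using Lemma \ref{kolm}, we get
\begin{equation}\label{beta}
\E\beta^{1/2}\le C\eps^{1/2}.
\end{equation}
Next rotate the phases in $B$. By \eqref{rec} and Lemma \ref{kolm},
\[
\E_B\,\nu_{j+1}^{1/2}\le C(1+\beta)^{1/2}n_j^{1/2},
\]
so that $\E\log(\nu_{j+1}/n_j)\le C$.

Put $a_j=\log(\nu_j/|F_j|)\ge0$. The last bound and \eqref{sub} give
\[
\E a_{j+1}\le C+\E\log(1+\Lambda^{-1/2}e^{a_j})\le C+\E a_j-\E\min\{a_j,\tfrac12\log\Lambda\}.
\]
Since $a_0\le C$, summation and Markov's inequality show that for $J\ge1$
\begin{equation}\label{multi}
\sum_{j<J}\Pr\{\nu_j>\Lambda^{1/4}|F_j|\}\le\frac{CJ}{\log\Lambda}\le\frac J2,
\end{equation}
provided that $\Lambda$ is large.

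Let $\cG_j$ be the event on which
\[
\nu_j\le\Lambda^{1/4}|F_j|,\qquad\beta\le\eps^{1/2},\qquad i_{j+1}=i(F_j/|F_j|).
\]
This event does not depend on the phases in $B$. The index $i_{j+1}$ is independent of $(F_j,\nu_j)$. Hence \eqref{beta} and \eqref{multi} imply, for small $\lambda_0$,
\begin{equation}\label{good}
\sum_{j<J}\Pr(\cG_j)\ge\frac J{2n}-C\eps^{1/4}J\ge\frac J{4n}.
\end{equation}

\subsubsection{Estimation of the gain from one cube}
Assume that $\cG_j$ holds. Put $F=F_j/|F_j|$ and
\[
1+X=\ip F{F_{j+1}}/|F_j|,\qquad Y=\ip{F^\perp}{F_{j+1}}/|F_j| .
\]
Let $s_0$ be the unimodular constant in Lemma \ref{kernel}. By \eqref{rec}, $\|M_B-s_0\|\le C\eps^{1/2}$, so $M_B$ is invertible. With $Z_B=(1-M_BD_B)^{-1}$ we have $\cT_B=M_B^{-1}(Z_B-1)$. Thus \eqref{rec} gives
\[
X=\eps\ip{h_1}{(Z_B-1)g},\qquad Y=\eps\ip{h}{(Z_B-1)g},\qquad g=\frac{r^{d/2}\varphi}{\eps|F_j|}.
\]
Here $h_1$ and $h$ are the images of $F$ and $F^\perp$ under the adjoint of $r^{-d/2}\sigma(1+\cT^-S)M_B^{-1}$. The vectors $g,h_1,h$ do not depend on the phases in $B$.

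By \eqref{field}, \eqref{par} and the definition of $\cG_j$, the vectors $g$ and $h$ lie within distance $C\vartheta$ in $\ell^2(B)$ of
\[
u\mapsto(\kappa/\eps)\,r^{d/2}K(u)F\qquad\text{and}\qquad u\mapsto s_0r^{-d/2}F^\perp,
\]
respectively. Let $A=\{u\in B:\dist(u,B^c)>\vartheta r\}$, so that $|B\setminus A|\le C\vartheta r^d$. For small $\vartheta$, \eqref{turn} now gives a constant $c_0\in(0,1)$ such that
\begin{equation}\label{vectors}
\begin{gathered}
\|g\|+\|h\|+\|h_1\|\le C,\qquad|\ip gh|\ge c_0,\\
\|\chi_{B\setminus A}\,g\|^2+\|\chi_{B\setminus A}\,h\|^2\le C\vartheta .
\end{gathered}
\end{equation}

Only $|Y|$ matters below. We may therefore multiply $h$ by a phase and assume that $-i\ip gh>0$. Put $W=M_BD_B$ and
\[
P=Z_B+Z_B^*-1=Z_B^*(1-W^*W)Z_B\ge0 .
\]
This operator measures the losses of the cube. Since $\overline Y=\eps\ip g{(P-Z_B)h}$, we have
\[
\Xi:=1+\frac i2\big(Y-\eps\ip g{Z_Bh}\big)=1+i\re Y-\frac{i\eps}2\ip g{Ph}.
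\]
The first expression is holomorphic under rotation of the phases in $B$, and at $D_B=0$ it is at least $1+c_0\eps/2$. The second has modulus at most $(1+|Y|^2)^{1/2}(1+\eps|\ip g{Ph}|)$. By \eqref{rot},
\begin{equation}\label{Y}
\E_B\log(1+|Y|^2)\ge\frac{c_0\eps}2-2\mathcal E,\qquad\mathcal E:=\E_B\log(1+\eps|\ip g{Ph}|).
\end{equation}

For $b\ge3$ we have the elementary inequality
\begin{align}\label{elem}
4b^2\log\Big(1+\frac{|Y|^2}{|1+X|^2}\Big)\ge{}&\log(1+|Y|^2)-\log\Big(1+\frac{|Y|^2}{b^2}\Big)\notag\\
&-3\log b\,\log\Big(1+\frac{|X|^2}{b^2}\Big).
\end{align}
Indeed, if $|X|\le b$, then the left side is at least $\log(1+|Y|^2)$ by concavity. If $|X|>b$, then the right side is negative.

Since $Z_B-1=WZ_B$, inequality \eqref{kolm1} bounds the $\E_B$-mean of the two subtracted terms by $C\eps b^{-1}\log b$. Fix $b$ so that this is at most $c_0\eps/4$. We also have $|F_{j+1}|^2/|F_j|^2\ge|1+X|^2+|Y|^2$, and $\E_B\log|1+X|\ge0$ by \eqref{rot}. Thus \eqref{Y} and \eqref{elem} give
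\begin{equation}\label{gain}
\E_B\log\frac{|F_{j+1}|}{|F_j|}\ge c\eps-C\mathcal E\qquad\text{on }\cG_j .
\end{equation}

\subsubsection{Estimation of $\mathcal E$}
Assume that $\eta r^d\le\eps^2$. Since $P\ge0$, we have $|\ip g{Ph}|\le\sum_f\ip f{Pf}$, where $f$ runs over the restrictions of $g$ and $h$ to $A$ and to $B\setminus A$. So it suffices to estimate $\log(1+\eps\ip f{Pf})$ for these four vectors. By \eqref{rot}, $\E_BP=1$. In view of \eqref{vectors}, the two restrictions to $B\setminus A$ contribute at most $C\vartheta\eps$ to $\mathcal E$.

Let $f$ be one of the restrictions to $A$, and put $W_A=M_AD_A$. By \eqref{res},
\[
\ip f{Pf}=\|(1-W_A^*W_A)^{1/2}(1-W_A)^{-1}f\|^2 .
\]
The trace $\tau=\Tr(1-W_A^*W_A)$ does not depend on the phases in $A$. Relation \eqref{rot} gives $\E_A\ip f{Pf}=\|f\|^2\le C$, and Lemma \ref{kolm} gives $\E_A\ip f{Pf}^{2/5}\le C\tau^{2/5}$. Hence
\begin{equation}\label{deep}
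\E_A\log(1+\eps\ip f{Pf})\le C\min\{\eps,(\eps\tau)^{2/5}\}\le C\eps^{1/2}\tau^{1/3}.
\end{equation}
By \eqref{flux},
\[
\tau=\eta|A|+\varrho^2\sum_{y\in A}\sum_{x\notin A}(1-|w_x|^2)|R^A_{xy}|^2 .
\]
By symmetry and \eqref{one}, the terms with $x\in B\setminus A$ have total mean at most $\eta|B|\le C\eps^2$. By \eqref{mono1}, the $\E_{B^c}$-mean of the terms with $x\notin B$ is at most $\cC_{A\cup B^c}(A,B^c)$. So \eqref{cond1} gives $\E\tau^{1/3}\le C\vartheta^{-d}\eps^{2/3}$. Together with \eqref{deep}, this shows that
\begin{equation}\label{err}
\E\,\mathcal E\mathbf 1_{\cG_j}\le C\vartheta\eps+C\vartheta^{-d}\eps^{7/6}.
\end{equation}

Let $J$ be the largest integer with $\eta\Lambda^{dJ}\le\eps^2$, and suppose that $J\ge1$. Use \eqref{gain} on $\cG_j$ and \eqref{sub} on its complement. With \eqref{good} and \eqref{err} we obtain
\[
\E\log|F_J|\ge\eps J\Big(\frac c{4n}-C\vartheta-C\vartheta^{-d}\eps^{1/6}\Big).
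\]
Now fix $\vartheta$, $\Lambda$ and $\lambda_0$, in this order, so that the earlier requirements hold and the bracket is at least $c/(8n)$. Lemma \ref{sumrule} gives
\[
\cL(\varrho)\ge c\eps\log(\eps^2/\eta)-C .
\]
For $J<1$ this bound follows from $\cL\ge0$. Since $\eps\log(1/\eps)$ is bounded, the lower bound in Theorem \ref{unitary} follows.\qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{cordim}}
By translation invariance we may take $x=o$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $D_0$ be multiplication by $\omega\mathbf 1_{\X\setminus\{o\}}$. For an operator $N$ with $\|N\|<1$ put $f=(1-ND_0)^{-1}Ne_o$ and $\Theta(N)=f_o$. Then
\[
\|f\|^2<\|e_o+D_0f\|^2=1+\|f\|^2-|f_o|^2 .
\]
Hence $\Theta$ is a holomorphic function with values in the open unit disc. Moreover $\Theta(\varrho S)=\varrho\theta_o(\varrho)$.

Let $z=E+it$ and $S_z=(\lambda T-z+i)(\lambda T-z-i)^{-1}$. By the spectral theorem, $\|S_z-S\|\le2t$ and $\|S_z\|\le1-c_Et$, where $c_E\in(0,1]$ depends on $K$ and $E$. Take $\varrho=1-t$. The segment from $\varrho S$ to $S_z$ has length at most $3t$ and lies in the ball of radius $1-c_Et$. By the Schwarz--Pick lemma, the points $\Theta_z:=\Theta(S_z)$ and $\varrho\theta_o$ are at a hyperbolic distance bounded in terms of $c_E$. So \eqref{site} gives
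\begin{equation}\label{compare}
\Big|\log\frac{1-|\Theta_z|^2}{t}-\log\|\alpha^o(\varrho)\|^2\Big|\le C_E .
\end{equation}

Put $\phi=G(z)e_o/G_{oo}(z)$ and $q=1/G_{oo}(z)-V_o$. The vectors $f^\pm=(\lambda T-z\pm i)\phi$ satisfy
\[
f^+=S_zf^-,\qquad f^\pm_o=q\pm i,\qquad f^-_y=\omega_yf^+_y\quad(y\ne o).
\]
Thus $\Theta_z=(q+i)/(q-i)$. Substituting this into $G_{oo}=1/(q+V_o)$, we get
\begin{equation}\label{img}
\im G_{oo}(z)=\frac{1-|\Theta_z|^2}{(1+V_o^2)\,|1-\omega_o\Theta_z|^2}.
\end{equation}
The variable $\Theta_z$ does not depend on $V_o$. Hence $\E\log|1-\omega_o\Theta_z|=0$, and $\E\log(1+V_o^2)$ is a finite constant. By \eqref{compare}, $\log(\rho_o(z)/t)-\cL(1-t)$ is bounded in $t$. Since $t\le\eta\le2t$, Theorem \ref{unitary} gives \eqref{mainbound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cordim}]
Let $t_k=2^{-k}$, and define $d_k(E)$ by
\[
1-|\Theta_{E+it_k}|^2=t_k^{1-d_k(E)} .
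\]
Fix $E$. By \eqref{res2}, as a function of a single phase $\omega_y$ the vector $\alpha^o$ has the form $(f_0+\omega_yf_1)/(1-\gamma\omega_y)$. Thus $\log\|\alpha^o\|^2$ is a difference of two functions of the form $\log(b+\re(b'\omega_y))$ with $|b'|\le b$. Its variance in $\omega_y$ is therefore bounded by an absolute constant.

By \eqref{compare}, Chebyshev's inequality and the Borel--Cantelli lemma, resampling $\omega_y$ almost surely changes neither $\limsup d_k$ nor $\liminf d_k$. By Kolmogorov's zero--one law, both are almost surely constant. The $d_k$ are uniformly bounded, so Theorem \ref{main} and Fatou's lemma give, almost surely,
\begin{equation}\label{dk}
\limsup_kd_k(E)\ge\frac{c_1\lambda}{1+E^2},\qquad\liminf_kd_k(E)\le\frac{c_2\lambda}{1+E^2}.
\end{equation}
The set of $E$ for which \eqref{dk} fails does not depend on $V_o$, and by Fubini's theorem it is almost surely a Lebesgue null set. The average of $\mu_o$ over $V_o$ is absolutely continuous \cite{SW}. Hence, almost surely, \eqref{dk} holds for $\mu_o$-almost all $E$.

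Put $p(z)=|1-\omega_o\Theta_z|/(1-|\Theta_z|^2)\ge1/2$. Formula \eqref{img} becomes
\begin{equation}\label{img2}
\im G_{oo}(E+it_k)=\frac{t_k^{d_k(E)-1}}{(1+V_o^2)\,p(E+it_k)^2}.
\end{equation}
Since $\mu_o([E-t,E+t])\le2t\im G_{oo}(E+it)$, the first claim follows.

For the second claim, let $I$ be a bounded interval and $I'$ its neighbourhood of radius one. By the Schwarz--Pick lemma, $p(E'+it)\ge c\,p(E+it)$ for $|E-E'|\le t$. Therefore
\[
\mu_o\{E\in I:p(E+it_k)>k^2\}\le\int_{I'}\im G_{oo}(E'+it_k)\,\mathbf 1\{p(E'+it_k)>ck^2\}\,dE'.
\]
By \eqref{img}, the mean of the integrand over $\omega_o$ is bounded by a tail of the Poisson kernel, and so by $Ck^{-2}$. By the Borel--Cantelli lemma, almost surely and for $\mu_o$-almost all $E$, we have $p(E+it_k)\le k^2$ for all large $k$.

Take such an $E$, and suppose that $\mu_o([E-t,E+t])=O(t^\gamma)$ for some $0<\gamma<1$. Then $\im G_{oo}(E+it)=O(t^{\gamma-1})$. Relations \eqref{img2} and \eqref{dk} force $\gamma\le c_2\lambda/(1+E^2)$. We may assume that $c_2\lambda_0<1$, so the second claim follows.
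\end{proof}

\section{Appendix}
\begin{lem}\label{kernel}
The operator $T$ is bounded. For $\lambda\le\lambda_0$ we have
\[
S=s_0+\kappa(T+T'),\qquad|s_0|=1,\qquad|\kappa|=\eps,\qquad\|T'\|\le C\lambda .
\]
Here $T'$ is a convolution whose kernel extends to a smooth function on $\R^d$, and for $0\le l\le d+1$
\[
\|\nabla^lT'(u)\|\le C\lambda|u|^{-d-l},\qquad|u|\ge1 .
\]
In particular, if $\dist(A,B)\ge\ell\ge1$, then
\begin{equation}\label{hs}
\|\chi_BS\chi_A\|_2^2\le C\eps^2|A|\ell^{-d}.
\end{equation}
\end{lem}
\begin{proof}
For a $2\pi\Z^d$-periodic matrix function $f$ put
\[
[f]=\max_{l\le2d+2}\ \sup_{0<|k|\le\pi}|k|^l\|\nabla^lf(k)\| .
\]
The Leibniz rule gives $[fg]\le C[f][g]$.

Using a radial dyadic partition of unity, write $K(u)=\sum_{j\ge0}2^{-jd}K_0(2^{-j}u)$ for $|u|\ge1$. Here $K_0\in C_c^\infty(\R^d\setminus\{0\})$ has integral zero. By Poisson summation, the symbol of $T$ is
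\[
\widehat T(k)=\sum_{j\ge0}\sum_{v\in\Z^d}\widehat K_0(2^j(k+2\pi v)).
\]
Since $\widehat K_0$ is a Schwartz function that vanishes at zero, $[\widehat T]\le C$.

The Neumann series for $S=1+2i(\lambda T-E-i)^{-1}$ gives the decomposition with
\[
s_0=\frac{E-i}{E+i},\qquad\kappa=\frac{-2i\lambda}{(E+i)^2},\qquad T'=\sum_{l\ge2}\Big(\frac\lambda{E+i}\Big)^{l-1}T^l .
\]
Hence $[\widehat{T'}]\le C\lambda$. Choose $\phi\in C_c^\infty((-2\pi,2\pi)^d)$ whose $2\pi\Z^d$-translates sum to one. The formula
\[
T'(u)=(2\pi)^{-d}\int e^{ik\cdot u}\phi(k)\widehat{T'}(k)\,dk
\]
extends the kernel to $\R^d$. Split the integral smoothly into the regions $|k|\asymp2^{-j}$, and integrate by parts $2d+2$ times in each. This gives
\[
\|\nabla^lT'(u)\|\le C\lambda\sum_j2^{-j(d+l)}\min\{1,(2^j/|u|)^{2d+2}\}\le C\lambda|u|^{-d-l}.\qedhere
\]
\end{proof}

The next lemma is a form of Kolmogorov's inequality. For Hilbert--Schmidt bounds of this kind in localization theory see \cite{AENSS}.

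\begin{lem}\label{kolm}
Let $W$ be a finite square matrix with $\|W\|<1$. Let $\xi$ be uniform on the unit circle, and put $Z=(1-\xi W)^{-1}$. For all vectors $g,h$,
\begin{equation}\label{kolm1}
\E\log(1+|\ip h{Zg}|^2)\le C\|h\|\|g\| .
\end{equation}
For all Hilbert--Schmidt operators $X,Y$ and $0<p<1$,
\[
\E\|XZY\|_2^p\le C_p\|X\|_2^p\|Y\|_2^p .
\]
\end{lem}
\begin{proof}
The function $q=\ip f{Zf}$ is holomorphic in $\xi$ and has nonnegative real part for $|\xi|\le1$. Hence
\[
\E\log(1+|q|^2)\le2\E\log|1+q|=2\log(1+\|f\|^2)\le2\|f\|^2 .
\]
After rescaling we may assume that $\|g\|=\|h\|$. By polarization, $|\ip h{Zg}|$ is at most the largest of the four values $|q|$ with $f=g+i^kh$. This proves \eqref{kolm1}.

Replacing $g$ by $g/y$, we get $\Pr\{|\ip h{Zg}|>y\}\le C\|h\|\|g\|/y$ for all $y>0$. Therefore $\E|\ip h{Zg}|^p\le C_p\|h\|^p\|g\|^p$.

The operators $X$ and $Y$ have finite rank, so we may regard them as matrices. Apply the last bound to $h=X^*\gamma$ and $g=Y\gamma'$, where $\gamma,\gamma'$ are independent standard complex Gaussian vectors. We have $\E\|X^*\gamma\|^p\le\|X\|_2^p$ and $\E\|Y\gamma'\|^p\le\|Y\|_2^p$. By the equivalence of Gaussian moments, $\E|\ip\gamma{N\gamma'}|^p\ge c_p\|N\|_2^p$ for every matrix $N$. The second claim follows.
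\end{proof}

The last lemma is the unitary version of Minami's estimate \cite{Mi}.

\begin{lem}\label{minami}
Let $M$ be a $2\times2$ matrix with $\|M\|<1$, and let $\omega_1,\omega_2$ be independent uniform phases. Put $W=M\operatorname{diag}(\omega_1,\omega_2)$ and $Z=(1-W)^{-1}$. Then $\E\det(Z+Z^*-1)\le1$.
\end{lem}
\begin{proof}
The determinant equals $\det(1-M^*M)\,|\det(1-W)|^{-2}$. In terms of symmetric tensor powers,
\[
\det(1-W)^{-1}=\sum_{k\ge0}\Tr\operatorname{Sym}^kW .
\]
The coefficient of $\omega_1^l\omega_2^{k-l}$ in this series is a diagonal entry of $\operatorname{Sym}^kM$ in the orthonormal monomial basis. By Parseval's identity,
\[
\E|\det(1-W)|^{-2}\le\sum_{k\ge0}\|\operatorname{Sym}^kM\|_2^2=\det(1-M^*M)^{-1}.\qedhere
\]
\end{proof}

\end{document}
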